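\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[centering,vscale=0.75,hscale=0.75]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{question}[subsection]{Question}
\theoremstyle{definition}
\newtheorem{defin}[subsection]{Definition}
\newtheorem{recollection}[subsection]{Recollection}
\newtheorem{construction}[subsection]{Construction}
\newtheorem{example}[subsection]{Example}
\newtheorem{notation}[subsection]{Notation}
\numberwithin{equation}{subsection}

\newcommand{\bA}{\mathbb A}
\newcommand{\bF}{\mathbb F}
\newcommand{\bN}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
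\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\fn}{\mathfrak n}
\newcommand{\kbar}{\overline k}
\newcommand{\etabar}{\overline\eta}
\newcommand{\Qlbar}{\overline{\bQ}_\ell}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\fil}{fil}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\cHom}{\mathcal H om}
\DeclareMathOperator{\cEnd}{\mathcal E nd}

\title{A Weyl law for wildly ramified local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For ranks smaller than the characteristic, we find the exact exponential growth rate, in terms of the conductor, of the finite sets appearing in Deligne's finiteness theorem on a variety of dimension at least two with ample boundary.
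The main step is to recover a local system from its restriction to one curve and from a finite jet of its wild ramification at a few points at infinity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the number of $\ell$-adic local systems with bounded wild ramification on a higher dimensional variety over a finite field.\medskip

Let $X$ be a normal, projective, geometrically connected variety of dimension $n$ over a finite field $k=\bF_q$ of characteristic $p$.
Let $D$ be an ample effective Cartier divisor such that $U:=X-D$ is smooth, and fix a prime $\ell\neq p$.
By a local system we mean a lisse $\Qlbar$-sheaf.
Artin--Schreier theory provides infinitely many geometrically distinct local systems of rank one on $U$, so any count requires a bound on the ramification.

\begin{defin}\label{def_bounds}
Let $\cL$ be a local system of rank $r$ on $U$ and let $d\geq 0$ be real.
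Consider a smooth connected curve $C$ over $\kbar$, a morphism $f:C\to X$ with $f(C)\not\subset D$, and a point $x$ of multiplicity $m_x>0$ in $f^*D$.
Let $\lambda_1,\dots,\lambda_r$ be the slopes of $f^*\cL$ at $x$ for the upper numbering filtration, repeated with multiplicity.
We say that $\cL$ has \emph{Swan conductors bounded by $dD$} if $\sum\lambda_i\leq dm_x$ for all $(C,f,x)$, and \emph{log conductors bounded by $dD$} if $\max\lambda_i\leq dm_x$ for all $(C,f,x)$.
\end{defin}

The first condition is the one used in \cite{EK}, and the second is the one used in \cite{HTa,HTb}.
Deligne proved that, up to twist by characters of $\Gal(\kbar/k)$, only finitely many irreducible local systems of given rank satisfy either of them \cite[Theorem 2.1]{EK}.
His argument gives no estimate when $n\geq 2$, and leaves the following

\begin{question}\label{question}
How fast does the number of local systems of bounded rank with conductors bounded by $dD$ grow with $d$?
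\end{question}

On curves, the Langlands correspondence turns such questions into counts of automorphic forms.
Exact formulas for special kinds of ramification are due to Drinfeld \cite{Dri81}, Deligne--Flicker \cite{DF} and Yu \cite{Yu}; see \cite{Del15} for Deligne's conjectures.
Fouvry, Kowalski and Michel \cite{FKM} gave upper bounds for arbitrary conductors by means of spherical codes.
In dimension $n\geq 2$ there are no automorphic forms to count.
The finiteness theorem has been reproved and extended through estimates for Betti numbers by Sawin, Forey, Fresán and Kowalski \cite{SFFK} and by Hu and Teyssier \cite{HTa}, the latter with bounds uniform in $\ell$ and in families.
These works do not determine the rate of growth.\medskip

We answer Question \ref{question} when the rank is smaller than $p$.
Put
$$
v(d):=\frac{(D^n)}{n!}\,d^n ,
$$
so that $v(d)$ is the leading term of $\dim H^0(X,\cO(dD))$.

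\begin{thm}\label{thm_swan}
Assume that $n\geq 2$ and $1\leq r<p$.
The number of irreducible local systems on $U$ of rank at most $r$ with Swan conductors bounded by $dD$, counted up to twist, is
$$
q^{\,v(d)+O(d^{n-1/2}\log d)} .
$$
\end{thm}

\begin{thm}\label{thm_log}
Assume that $n\geq 2$ and $1\leq r<p$.
The number of semisimple local systems on $U$ of rank $r$ with log conductors bounded by $dD$, counted up to geometric isomorphism, is
$$
q^{\,r\cdot v(d)+O(d^{n-1/2}\log d)} .
$$
If $U$ has a geometrically connected finite étale cover of degree $r$, the same formula holds for the number of geometrically irreducible ones.
\end{thm}

The main term in Theorem \ref{thm_swan} does not depend on $r$, and characters alone account for it.
This is particular to higher dimension.
On a curve, there are about $q^{\deg\fn}$ characters of conductor at most $\fn$, against about $q^{2\deg\fn}$ cusp forms on $\GL_2$.

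\begin{example}
Let $\Delta\subset\mathbb R^n$ be a lattice polytope with $0$ in its interior and let $(X,D)$ be the associated toric variety with its ample divisor.
Then $U=\mathbb G_m^n$ has Kummer covers of every degree $r<p$.
For $n\geq 2$, it thus carries $q^{(r\operatorname{vol}(\Delta)+o(1))d^n}$ geometrically irreducible local systems of rank $r$ with log conductors bounded by $dD$.
\end{example}

Both theorems come from a statement in which each slope is weighed separately.

\begin{defin}
A \emph{profile of rank $r$} is a nonempty closed subset $\Sigma\subset[0,1]^r$ which is stable under permuting the coordinates and under decreasing them.
We put
$$
\kappa(\Sigma):=\max_{\lambda\in\Sigma}\ (\lambda_1^n+\dots+\lambda_r^n).
$$
In the notation of Definition \ref{def_bounds}, we say that $\cL$ is \emph{bounded by $(\Sigma,dD)$} if $(\lambda_1,\dots,\lambda_r)\in dm_x\cdot\Sigma$ for all $(C,f,x)$.
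We write $N(\Sigma,dD)$ for the number of geometric isomorphism classes of semisimple local systems on $U$ of rank $r$ bounded by $(\Sigma,dD)$.
\end{defin}

\begin{thm}\label{thm_main}
Assume that $n\geq 2$ and let $\Sigma$ be a profile of rank $r<p$. Then
$$
\log_q N(\Sigma,dD)=\kappa(\Sigma)\cdot v(d)+O(d^{n-1/2}\log d).
$$
\end{thm}

These results have two limits.
The case $r\geq p$, where wild inertia may act through a non abelian group, is not treated.
Also, Theorem \ref{thm_swan} concerns rank at most $r$.
For irreducible local systems of rank exactly $r$ with Swan conductors bounded by $dD$, and in the presence of a cover as in Theorem \ref{thm_log}, we only place the main term between $r^{1-n}v(d)$ and $v(d)$.\medskip

The lower bounds are obtained from Witt vectors, and the difficulty lies in the upper bound.
Near a point $z\in D$ at which the Swan conductor of $\cEnd(\cL)$ does not drop, the reduction of $\cL$ modulo $\ell$ becomes a sum of $r$ characters on a tame cover (Proposition \ref{splitting}).
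Each of them is described by a Laurent expansion in $n$ variables.
We build a family of curves which reach $D$ only at a finite set $Z$ of such points, and which are tangent to one another there to order about $\sqrt d$.
The wild ramification of $\cL$ on these curves depends only on those coefficients of the expansions which are indexed by the lattice points of certain simplices.
The degree of $Z$ compensates for the thinness of the simplices, and the count of coefficients yields $\kappa(\Sigma)v(d)$.

It remains to see that little else is needed to identify $\cL$.
By the Deligne--Laumon theorem, two local systems with the same coefficients which agree on one suitable member of the family are geometrically isomorphic (Proposition \ref{rigidity}).
The local systems on that member are counted by the Langlands correspondence, and for $n\geq2$ they fit in the error term.

For this to work, $Z$ and the chosen member must be defined over small extensions of $k$.
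We ensure this with the Betti number estimates of Hu and Teyssier \cite{HTa} and the complexity theory of \cite{SFFK}.
The device of using such estimates to find, in a finite list, a section which is general for a given $\cHom$-sheaf is due to Hu and Teyssier \cite{HTb}.

\subsection*{Linear overview}
Section 2 gathers what we need on Swan conductors in families and bounds the number of local systems on a curve.
Section 3 attaches a wild type to a local system at a good point of $D$ and counts the truncations of wild types.
The family of test curves is the object of Section 4, which ends with the upper bound.
Section 5 contains the lower bounds and completes the proofs.

\begin{notation}
The following conventions are in force throughout.
\begin{itemize}\itemsep=0.15cm
\item We assume $n\geq 2$ and put $E:=D_{\mathrm{red}}$.
\item Unless otherwise stated, implied constants may depend on $X$, $D$, $\Sigma$, $\ell$ and on choices made independently of $d$, but not on $d$ or $\cL$.
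\item Betti numbers $h^i_c$ and Euler characteristics $\chi_c$ are geometric. We write $\etabar$ for a geometric generic point of an irreducible base.
\item We identify the group of roots of unity of $p$-power order in $\Qlbar$, and hence in $\overline{\bF}_\ell$, with $\bQ_p/\bZ_p$.
\end{itemize}
\end{notation}

\section{Swan conductors in families of curves}

\begin{recollection}[{\cite[Chapters 1 and 2]{Katz88}}]
After choosing a lattice, a local system $\cL$ has a reduction $\overline\cL$ with coefficients in a finite field $\Lambda\subset\overline{\bF}_\ell$, which we enlarge freely.
On a curve, $\cL$ and $\overline\cL$ have the same slopes.

Let $C$ be a possibly singular curve over an algebraically closed field and let $\cM$ be a local system on $C$.
We write $\sw(C,\cM)$ for the sum of the Swan conductors of $\cM$ at the points at infinity of the normalization of $C_{\mathrm{red}}$.
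The Grothendieck--Ogg--Shafarevich formula reads
\begin{equation}\label{GOS}
\sw(C,\cM)=\rk\cM\cdot\chi_c(C,\Qlbar)-\chi_c(C,\cM).
\end{equation}
\end{recollection}

\begin{thm}[{Deligne--Laumon \cite[Théorème 2.1.1]{Lau}}]\label{DL}
Let $Y\to S$ be a smooth separated morphism of relative dimension one between schemes of finite type over $\kbar$.
Let $B\subset Y$ be a closed subscheme étale over $S$, with complement $j:Y^\circ\hookrightarrow Y$.
Let $\cM$ be a locally constant sheaf of $\Lambda$-vector spaces of constant finite rank on $Y^\circ$.
For $x\in B$, let $\sw_x(\cM)$ be the Swan conductor at $x$ of the restriction of $\cM$ to the geometric fibre through $x$.
Then $x\mapsto\sw_x(\cM)$ is constructible and lower semicontinuous on $B$.
If it is locally constant, then $j_!\cM$ is universally locally acyclic over $S$.
\end{thm}

The reference takes $B$ finite over $S$ and sums over its fibres.
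The form above follows by étale localization.

\begin{cor}\label{DL_cor}
In the setting of Theorem \ref{DL}, the following hold.
\begin{enumerate}\itemsep=0.15cm
\item If $\sw_x(\cM)$ is locally constant, the formation of $j_*\cM$ commutes with restriction to the geometric fibres of $Y\to S$.
\item Assume that $S$ is smooth and connected and that $B$ is finite over $S$. Let $b\in S(\kbar)$ be a point at which $\sum_{x\in B_b}\sw_x(\cM)$ takes its generic value.
Then $\sw_x(\cM)$ is locally constant near $B_b$.
If moreover $Y\to S$ is proper, then $h^i_c(Y^\circ_b,\cM)=h^i_c(Y^\circ_{\etabar},\cM)$ for all $i$.
\end{enumerate}
Assertion (2) also holds when $\cM$ is a lisse $\Qlbar$-sheaf.
\end{cor}

\begin{proof}
For (1), the dual $\cM^\vee$ has the same Swan conductors as $\cM$, so $j_!\cM^\vee$ is universally locally acyclic.
Its relative Verdier dual is $Rj_*\cM(1)[2]$.
The relative dual of a universally locally acyclic complex commutes with base change \cite[Proposition 3.4 (ii)]{HS}, whence (1).

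For (2), we may assume that $B$ is a disjoint union of sections.
On each of them, the Swan conductor is at most its generic value, with equality on an open set.
The hypothesis forces equality at $b$ for every section.
So $j_!\cM$ is universally locally acyclic over a neighbourhood of $b$, and in the proper case its higher direct images are locally constant there.
For a $\Qlbar$-sheaf, apply this to the reduction of a lattice, then to its quotients by powers of the uniformizer by dévissage, and pass to the limit.
\end{proof}

\subsection{Finding general fibres}\label{general_fibres}
Until the end of the proof of Proposition \ref{typical}, we assume that $D$ is very ample.
We embed $X$ in $\bP^N$ by $|D|$, so that $U$ is closed in $\bA^N$.

\begin{thm}[Hu--Teyssier]\label{betti}
Let $d\geq 1$ and let $\cM$ be a local system on $U_{\kbar}$ with log conductors bounded by $dD$.
For every linear subspace $\Pi\subset\bP^N_{\kbar}$, we have
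$$
\sum_i h^i_c(U_{\kbar}\cap\Pi,\cM)=O(d^n\cdot\rk\cM),
$$
with an implied constant independent of $\Pi$ and $\cM$.
\end{thm}

This is the special case of \cite[Corollary 7.30]{HTa}, as recalled in \cite[\S3]{HTb}, in which the family is a universal linear section of $X$ and the strata are the preimages of $U$ and $D$.
One applies it to the reduction of $\cM$ extended by zero, with the bound $\lceil d\rceil\cdot\cO_D$.

\begin{recollection}\label{complexity}
The \emph{complexity} $c(K)$ of $K\in D^b_c(\bA^M_{\kbar},\Qlbar)$ is the maximum, over $0\leq m\leq M$, of the sum of the compactly supported Betti numbers of $K$ on a generic affine subspace of dimension $m$.
We use three facts, with constants depending only on the dimensions involved.
\begin{enumerate}\itemsep=0.15cm
\item We have $c(K\otimes K')=O(c(K)c(K'))$. If $f$ is an affine linear map, then $c(f^*K)$ and $c(Rf_!K)$ are $O(c(K))$ \cite[Theorem 1.1]{SFFK}.
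\item The constant sheaf on the zero locus of a bounded number of polynomials of degree at most $d$, where $d\geq 2$, has complexity $d^{O(1)}$ \cite{Katz01}. Here the constant also depends on the number of polynomials.
\item The closed set where the cohomology sheaves of $K$ fail to be lisse has degree $O(c(K))$ \cite[Theorem 6.23]{SFFK}. We only use that it contains $O(c(K))$ hyperplanes.
\end{enumerate}
\end{recollection}

\begin{prop}\label{typical}
For every $R\geq 1$, there is $c>0$ with the following property.
Let $d\geq2$ and $M\leq R$. Consider at most $R$ pairs $(Y,\cM)$ such that
\begin{itemize}
\item $Y\subset U_{\kbar}\times\bA^M$ is cut out by at most $R$ polynomials of degree at most $d$,
\item $\cM$ is a local system on $U_{\kbar}$ of rank at most $R$ with log conductors bounded by $dD$.
\end{itemize}
Let $B_1,\dots,B_M\subset\kbar$ be sets with more than $d^c$ elements.
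Then there is $b\in B_1\times\dots\times B_M$ such that
$$
h^i_c(Y_b,\cM)=h^i_c(Y_{\etabar},\cM)
$$
for all $i$ and all the given pairs.
In particular, if $\cM=\Qlbar$ and $Y_{\etabar}$ is empty, then $Y_b$ is empty.
\end{prop}

\begin{proof}
For each pair, take the direct image with compact support of $\cM|_Y$ on $\bA^M$, and let $K$ be the direct sum of these complexes.
The Betti numbers on a generic linear section are those on a general one defined over $\kbar$.
So Theorem \ref{betti} shows that $\cM$, viewed on $\bA^N$, has complexity $O(d^n)$.
By Recollection \ref{complexity} (1) and (2), we get $c(K)\leq d^{O(1)}$.

By Recollection \ref{complexity} (3), if $c$ is large there is $b_1\in B_1$ such that $K$ is lisse near the generic point of $\{b_1\}\times\bA^{M-1}$.
Restricting to this hyperplane preserves the generic rank of each cohomology sheaf of each summand of $K$.
The restriction again has complexity $d^{O(1)}$, so we may repeat the argument to choose $b_2,\dots,b_M$.
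Proper base change gives the equalities.
The last assertion holds because a nonempty variety has nonzero cohomology with compact support.
\end{proof}

The next lemma is Harder's argument \cite{Har} for the finite dimensionality of cusp forms, made uniform in the curve.

\begin{lem}\label{curve_count}
Let $\overline C$ be a smooth projective geometrically connected curve of genus $g$ over $\bF_Q$, let $\fn$ be an effective divisor and put $h:=g+\deg\fn+1$.
Up to geometric isomorphism, there are at most $Q^{O(h)}$ semisimple local systems of rank at most $r$ on $\overline C-\fn$ with Artin conductor at most $\fn$.
The implied constant depends only on $r$.
\end{lem}

\begin{proof}
It suffices to count irreducible local systems of rank $r$.
Fix an idèle $a$ of degree one. After a twist, we may assume that the determinant is trivial on $a$, hence of finite order.
By Lafforgue's theorem \cite[Théorème VI.9 and Corollaire VII.5]{Laf}, such local systems correspond injectively to cuspidal representations of $\GL_r$ with the same conductor.
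These have nonzero vectors fixed by the principal congruence subgroup of level $\fn$ \cite{JPSS}.
It is therefore enough to bound the dimension of the space of cusp forms of level $\fn$ invariant under $a$.

Such a form is a function on the isomorphism classes of vector bundles $\cV$ of rank $r$, with $0\leq\deg\cV<r$, equipped with a trivialization along $\fn$.
Suppose that two consecutive Harder--Narasimhan slopes of $\cV$ differ by more than $2h$, and let $\cV'\subset\cV$ be the corresponding step of the filtration.
By Serre duality, $H^1(\overline C,\cHom(\cV/\cV',\cV')(-\fn))=0$.
The constant term along the parabolic subgroup defined by $\cV'$ is an average over this group, so it equals the value of the form.
Hence cusp forms are supported on bundles all of whose slopes are $O(h)$.

Fix a divisor $\Delta$ of degree $O(h)$ such that $\cV(\Delta)$ is globally generated for all these bundles.
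Choosing $r$ generically independent sections embeds $\cV(\Delta)^\vee$ in $\cO^r$ with colength $O(h)$.
The subsheaves of finite colength of $\cO^r$ have generating series $\prod_{i=0}^{r-1}Z(\overline C,Q^iT)$.
By Weil's bound, its value at $T=Q^{-r-1}$ is at most $4^{r(g+1)}$.
So there are at most $Q^{O(h)}$ bundles to consider, and each has at most $Q^{r^2\deg\fn}$ trivializations along $\fn$.
\end{proof}

\section{Wild types}

\begin{recollection}\label{ASW}
For a ring $A$ of characteristic $p$, Artin--Schreier--Witt theory gives
$$
H^1(\Spec A,\bZ/p^e)=W_e(A)/(F-1)W_e(A).
$$
Let $\Omega$ be an algebraically closed field of characteristic $p$.
Over $\Omega((\varpi))$, the character attached to $(a_0,\dots,a_{e-1})$ has Swan conductor at most
\begin{equation}\label{brylinski}
\max\bigl(0,\ \max_i\,(-p^{e-1-i}\ord a_i)\bigr).
\end{equation}
If $c\in W_e(\Omega)$ is a unit and $m>0$ is prime to $p$, then $c[\varpi^{-m}]$ has Swan conductor exactly $p^{e-1}m$.
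See \cite{Bry} and \cite[\S3]{Kato}.

Put $T:=W(\kbar)[1/p]/W(\kbar)$ and let $A$ be a $\kbar$-algebra.
For $c=p^{-e}c'\in T$ and $x\in A$, we denote by
$$
\{c,x\}\in H^1(\Spec A,\bQ_p/\bZ_p)
$$
the class of $c'[x]\in W_e(A)$, where $\bZ/p^e$ is identified with $p^{-e}\bZ/\bZ$.
Since $p=VF$, it does not depend on $e$. It is additive in $c$ and satisfies $\{Fc,x^p\}=\{c,x\}$.
\end{recollection}

\subsection{Normal forms}
For an integer $\nu\geq1$ prime to $p$, put
$$
A_\nu:=\kbar[y_1,\dots,y_{n-1}]((\tau^{1/\nu}))
\quad\text{and}\quad
\Gamma_\nu:=\bN^{n-1}\times\tfrac1\nu\bZ_{>0}.
$$
For $\gamma=(\beta,j)\in\Gamma_\nu$, put $\xi^\gamma:=y^\beta\tau^{-j}$.
We call $\gamma$ \emph{primitive} if $\gamma\notin p\Gamma_\nu$, that is, if $(\beta,\nu j)$ is nonzero modulo $p$.

An \emph{arc} is a homomorphism $A_\nu\to\Omega((\varpi))$, with $\Omega$ algebraically closed, obtained from an embedding $\kbar\to\Omega$ by substituting elements of $\Omega[[\varpi]]$ for the $y_i$ and a nonzero element of $\varpi\Omega[[\varpi]]$ for $\tau^{1/\nu}$.
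It is \emph{monomial} if the embedding is the identity of $\kbar$ and all these elements are powers of $\varpi$.

\begin{defin}
A \emph{normal form} is a finitely supported family $u=(u_\gamma)$ of elements of $T$, indexed by the primitive $\gamma\in\Gamma_\nu$.
Its class is
$$
\{u\}:=\sum_\gamma\{u_\gamma,\xi^\gamma\}\in H^1(\Spec A_\nu,\bQ_p/\bZ_p).
$$
If $u_\gamma$ has order $p^e>1$, we call $p^{e-1}\gamma$ an \emph{exponent} of $u$.
The \emph{pole order} $\lambda(u)$ is the largest last coordinate of an exponent of $u$, with $\lambda(0):=0$.
\end{defin}

Distinct primitive indices give distinct exponents.
We regard a normal form for $\nu$ as a normal form for every multiple of $\nu$ prime to $p$.

\begin{lem}\label{monomial_arcs}
Let $u_1,\dots,u_r$ be normal forms with $r<p$ and let $\varepsilon>0$.
There is a monomial arc on which
$$
\Bigl|\frac{\sw\{u_i\}}{\ord\tau}-\lambda(u_i)\Bigr|<\varepsilon
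\qquad\text{for } 1\leq i\leq r.
$$
\end{lem}

\begin{proof}
We may assume that the $u_i$ are nonzero.
Among the exponents $(\beta,j)$ of $u_i$ with $j=\lambda(u_i)$, let $\gamma_i^*$ be the one with $\beta$ lexicographically smallest, and let $\gamma_i$ be the corresponding primitive index.
On the arc $y_h\mapsto\varpi^{e_h}$, $\tau^{1/\nu}\mapsto\varpi^{e_n}$, the order of the pole of $\xi^{(\beta,j)}$ is the linear form
$$
o(\beta,j)=e_n\nu j-e_1\beta_1-\dots-e_{n-1}\beta_{n-1}.
$$
The space $\bF_p^n$ is not a union of fewer than $p$ hyperplanes.
So we can fix the classes of $e_1,\dots,e_n$ modulo $p$ in such a way that each $o(\gamma_i)$ is prime to $p$.
In these classes, choose positive integers $e_{n-1},\dots,e_1,e_n$ in this order, each one large compared with the previous ones.
Then $o(\gamma_i^*)$ is positive and exceeds the value of $o$ at every other exponent of $u_i$.

By Recollection \ref{ASW}, the term of $\{u_i\}$ indexed by $\gamma_i$ has Swan conductor $o(\gamma_i^*)$, and the other terms have smaller Swan conductors.
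Hence $\sw\{u_i\}=o(\gamma^*_i)$.
Finally $\ord\tau=\nu e_n$, and $o(\gamma_i^*)/\nu e_n$ tends to $\lambda(u_i)$ as $e_n\to\infty$.
\end{proof}

\begin{lem}\label{normal_form}
For every $\chi\in H^1(\Spec A_\nu,\bQ_p/\bZ_p)$, there is a unique normal form $u$ such that $\chi-\{u\}$ vanishes on every arc.
\end{lem}

\begin{proof}
An element of $A_\nu$ is the sum of an element of $\kbar[y][[\tau^{1/\nu}]]$ and of finitely many terms $a\xi^\gamma$, with $a\in\kbar$ and $\gamma\in\Gamma_\nu$.
By induction along the $V$-filtration, the group $W_e(A_\nu)$ is generated by the $V^i[x]$ with $x$ of one of these two kinds.
Those of the first kind are integral on every arc, so their classes vanish there.
The class of $V^i[a\xi^\gamma]$ is $\{p^{i-e}[a],\xi^\gamma\}$, and the relation $\{c,\xi^{p\gamma}\}=\{F^{-1}c,\xi^\gamma\}$ brings us to a primitive index.
This proves existence.

A nonzero normal form has positive pole order, so its class is nonzero on some arc by Lemma \ref{monomial_arcs}.
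As $u\mapsto\{u\}$ is additive, uniqueness follows.
\end{proof}

\subsection{Counting truncations}
Let $k'\subset\kbar$ be a field with $Q$ elements.
The group $\mu_\nu\rtimes\Gal(\kbar/k')$ acts on $A_\nu$, fixing the $y_i$ and $\tau$, and it permutes the arcs.
It acts on normal forms as well: $\zeta\in\mu_\nu$ multiplies $u_{(\beta,j)}$ by $[\zeta]^{-\nu j}$, and the Galois group acts on the coefficients.
This action preserves pole orders.
By uniqueness, the map $\chi\mapsto u$ of Lemma \ref{normal_form} is equivariant.

\begin{defin}\label{def_type}
A \emph{wild type of rank $r$ over $k'$} is a multiset $\{u_1,\dots,u_r\}$ of normal forms, for some $\nu$, which is stable under $\mu_\nu\rtimes\Gal(\kbar/k')$.

Let $w=(w_1,\dots,w_{n-1})$ be positive integers and put $|w|:=\sum w_i$.
The \emph{$w$-truncation} $u^w$ of a normal form $u$ is obtained by setting $u_{(\beta,j)}$ to zero whenever $j\leq\langle w,\beta\rangle$.
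A wild type is truncated termwise.
\end{defin}

The discarded monomials have no pole on an arc such that
\begin{equation}\label{tangent_arc}
\ord y_i\geq w_i\cdot\ord\tau\qquad\text{for } 1\leq i\leq n-1.
\end{equation}
So $\{u\}$ and $\{u^w\}$ agree on all these arcs.

\begin{prop}\label{type_count}
Let $L\geq|w|$ and $\kappa\geq0$.
Consider the wild types $\{u_1,\dots,u_r\}$ over $k'$ with $\lambda(u_i)\leq L$ for all $i$ and $\sum_i\lambda(u_i)^n\leq\kappa L^n$.
The number of their $w$-truncations is at most $(2L)^{O(1)}Q^{\delta}$, where
$$
\delta=\frac{\kappa L^n+O(|w|L^{n-1})}{n!\,w_1\cdots w_{n-1}} .
$$
The implied constants depend only on $n$ and $r$.
\end{prop}

\begin{proof}
Split the wild type into orbits and let $u$ represent one of them.
Write the size of its orbit as $ef\leq r$, where $e$ is the size of the orbit under $\mu_\nu$.
Then $u$ is fixed by $\mu_{\nu/e}$.
Since $[\zeta]-1$ is a unit of $W(\kbar)$ for $\zeta\neq1$, the support of $u$ lies in $\Gamma_e$.
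Moreover $\varphi^f(u)=\zeta\cdot u$ for some $\zeta\in\mu_e$, where $\varphi$ is the Frobenius of $\kbar$ over $k'$.

Fix $e$, $f$, $\zeta$ and $\lambda:=\lceil\lambda(u)\rceil$ for each orbit. There are $(2L)^{O(1)}$ ways to do so.
Each coefficient of $u$ satisfies an equation $\varphi^f(u_\gamma)=[\zeta_\gamma]u_\gamma$ with a known root of unity $\zeta_\gamma$.
Looking at Witt coordinates, we see that this equation has $Q^{fi}$ solutions killed by $p^i$.
Now $u_{(\beta,j)}$ is killed by $p^i$, where $i$ is the number of integers $h\geq0$ with $p^hj\leq\lambda$.
The sum of these numbers $i$, over the primitive $(\beta,j)\in\Gamma_e$ with $\langle w,\beta\rangle<j$, is the cardinality of
$$
\Theta:=\{(\beta,j)\in\Gamma_e \ :\ \langle w,\beta\rangle<j\leq\lambda\}.
$$
So there are at most $Q^{f|\Theta|}$ possibilities for $u^w$.

The boxes $(\beta,j)+[0,1)^{n-1}\times[0,1/e)$, for $(\beta,j)\in\Theta$, are disjoint.
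They lie in the real simplex defined by $\beta\geq0$ and $\langle w,\beta\rangle-|w|\leq j\leq\lambda+1$.
Comparing volumes gives
$$
f|\Theta|\leq ef\,\frac{(\lambda+1+|w|)^n}{n!\,w_1\cdots w_{n-1}}
= ef\,\frac{\lambda(u)^n+O(|w|L^{n-1})}{n!\,w_1\cdots w_{n-1}} .
$$
Truncation is equivariant, so $u^w$ determines the truncation of the whole orbit.
The orbit has $ef$ members, all of pole order $\lambda(u)$, and we conclude by summing over the orbits.
\end{proof}

\subsection{The wild type of a local system}\label{local_setting}
Let $z\in E$ be a closed point at which $X$ and $E$ are smooth.
Let $s_1,\dots,s_{n-1},\tau$ be a regular system of parameters of $\cO_{X,z}$ such that $\tau$ is an equation of $E$.
We define $a_z$ by the equality $D=a_zE$ near $z$.
Fix an embedding $k(z)\subset\kbar$.
The substitution $s_i=\tau y_i$ maps $\widehat\cO_{X,z}=k(z)[[s,\tau]]$ to $A_\nu$, and gives a morphism
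$$
\theta:\Spec A_\nu\to U
$$
which is invariant under $\mu_\nu\rtimes\Gal(\kbar/k(z))$.

Let $\rho$ be a morphism from a neighbourhood of $z$ to $\bA^{n-1}$ whose restriction to $E$ is étale at $z$.
Then $\rho$ is smooth at $z$, and we may form the function $x\mapsto\sw_x$ of Theorem \ref{DL} on $E_{\kbar}$ near the points above $z$.
The next statement is an analogue of André's criterion \cite{And} for the formal decomposition of a flat connection to extend over a point of the polar divisor.

\begin{prop}\label{splitting}
Let $\cL$ be a local system on $U$ of rank $r<p$ bounded by $(\Sigma,dD)$.
Assume that $\sw_x(\cEnd(\cL))$ is locally constant near the points above $z$.
Then, for some $\nu$, the sheaf $\theta^*\overline\cL$ is a direct sum of $r$ characters.
The normal forms $u_1,\dots,u_r$ of their $p$-primary parts constitute a wild type over $k(z)$, and
$$
(\lambda(u_1),\dots,\lambda(u_r))\in a_zd\cdot\Sigma .
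$$
\end{prop}

\begin{proof}
Let $\overline z$ be the chosen geometric point above $z$.
The inertia group at $\overline z$ of the fibre of $\rho$ acts on $\overline\cL$ through a finite group. Let $\nu$ be the order of its tame quotient.
Let $Y$ be the cover of a small neighbourhood of $\overline z$ in $X_{\kbar}$ obtained by adjoining $\tau^{1/\nu}$.
It is a smooth relative curve over $\bA^{n-1}$, and the divisor $\tau^{1/\nu}=0$ is étale over $\bA^{n-1}$.
Passing to $Y$ multiplies Swan conductors by $\nu$, so those of $\cEnd(\overline\cL)$ remain constant.

Let $Y^*$ be the strict localization of $Y$ at the point above $\overline z$, with the divisor removed, and let $C^*\subset Y^*$ be the special fibre.
By Corollary \ref{DL_cor} (1), restriction is a ring isomorphism
$$
H^0(Y^*,\cEnd(\overline\cL))\longrightarrow H^0(C^*,\cEnd(\overline\cL)).
$$
By the choice of $\nu$, the monodromy group of $\overline\cL$ on $C^*$ is a $p$-group.
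Its representations over $\overline{\bF}_\ell$ are semisimple, and the irreducible ones have dimension a power of $p$.
Since $r<p$, the sheaf $\overline\cL|_{C^*}$ is a sum of characters once $\Lambda$ is large enough.
The corresponding orthogonal idempotents lift to $Y^*$.
As $\theta$ factors through $Y^*$, the first assertion follows.

The invariance of $\theta$ implies that $\mu_\nu\rtimes\Gal(\kbar/k(z))$ permutes the characters occurring in $\theta^*\overline\cL$.
So $\{u_1,\dots,u_r\}$ is a wild type.

Since $(s,\tau)$ is étale at $z$, the composite of a monomial arc with $\theta$ is the punctured completion of a smooth algebraic curve mapping to $X$.
On this curve, $D$ has multiplicity $a_z\ord\tau$.
Characters of order prime to $p$ are tame, so the slopes of $\cL$ there are the $\sw\{u_i\}$.
Thus $(\sw\{u_i\}/\ord\tau)_i$ lies in $a_zd\cdot\Sigma$.
The last assertion follows from Lemma \ref{monomial_arcs}, because $\Sigma$ is closed.
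\end{proof}

We fix one lattice for each $\cL$ and call $\{u_1,\dots,u_r\}$ the \emph{wild type of $\cL$ at $z$}.

\section{Test curves and the upper bound}

\subsection{Geometric situation}
Replacing $(D,d)$ by $(mD,d/m)$ changes neither $N(\Sigma,dD)$ nor $v(d)$.
By \cite[Theorem 1]{Ked}, every ample line bundle on the reduced projective scheme $E$ has a power which defines a finite morphism $E\to\bP^{n-1}$ over $k$, étale over a dense open set.
Using Serre vanishing to lift sections, we may therefore assume that $D$ is very ample and that such a morphism is given by sections
$$
x_0,\dots,x_{n-1}\in H^0(X,\cO(D)).
$$
Let $t\in H^0(X,\cO(D))$ be the section with divisor $D$, and put
$$
\rho:=(x_1/x_0,\dots,x_{n-1}/x_0):X-\{x_0=0\}\to\bA^{n-1}.
$$
Since $X$ is normal, its singular locus has dimension at most $n-2$.
We can thus fix a hypersurface $B\subset\bA^{n-1}_k$ over whose complement $E$ is finite étale and is contained in the smooth locus of $X$.
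Swan conductors at points of $E$ are taken relative to $\rho$.

In the rest of this section, $d$ is large and $\cL$ is a semisimple local system of rank $r<p$ bounded by $(\Sigma,dD)$.
Note that $\cEnd(\cL)$ has log conductors bounded by $dD$.
By Bertrand's postulate, we can choose distinct primes $m_1,\dots,m_{n-1}$ between $\sqrt d$ and $2^n\sqrt d$.

\begin{construction}\label{centres}
A \emph{centre} is a point $\alpha\in(\bA^{n-1}-B)(\kbar)$ such that $[k(\alpha_i):k]=m_i$ for all $i$.
There are at most $q^{O(\sqrt d)}$ centres.
Given one, let $P_i$ be the minimal polynomial of $\alpha_i$ over $k$ and put
$$
s_i:=P_i(x_i/x_0),\qquad H_i:=x_0^{m_i}s_i\in H^0(X,\cO(m_iD)).
$$
Let $Z\subset E$ be the common zero scheme of the $H_i$.
The $x_i$ have no common zero on $E$, so $x_0$ does not vanish on $Z$.
As the $m_i$ are pairwise coprime, the equations $P_1=\dots=P_{n-1}=0$ define a single reduced closed point of $\bA^{n-1}$, namely the image of $\alpha$.
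Hence $Z$ is the fibre of $E$ over this point. It is reduced and has $O(1)$ closed points.

At each $z\in Z$, choose a local equation $\tau$ of $E$ and an embedding $k(z)\subset\kbar$.
Then $(s,\tau)$ is a regular system of parameters, and we are in the setting of \ref{local_setting}.
Computing the intersection of $D$ with the divisors of the $H_i$ gives
\begin{equation}\label{degree_Z}
\sum_{z\in Z}a_z\deg z=(D^n)\,m_1\cdots m_{n-1}.
\end{equation}
We attach to $z$ the weights
$$
w_z:=\bigl(a_z(m_1-2),\dots,a_z(m_{n-1}-2)\bigr).
$$
\end{construction}

\begin{construction}
Given a centre, let $S$ be the affine space over $k$ of tuples $(l_1,\dots,l_{n-1})$ of sections of $\cO(D)$.
Its dimension does not depend on $d$.
The \emph{family of test curves} is the closed subscheme $\overline\cC\subset X\times S$ with equations
$$
H_i=t^{m_i-1}l_i\qquad(1\leq i\leq n-1).
$$
We put $\cC:=\overline\cC\cap(U\times S)$, and we write $\overline C_b$ and $C_b$ for the fibres over a point $b$ of $S$.
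\end{construction}

\begin{lem}\label{test_curves}
The family of test curves has the following properties.
\begin{enumerate}\itemsep=0.15cm
\item The complement of $\cC$ in $\overline\cC$ is $Z\times S$, and $\overline\cC\to S$ is smooth of relative dimension one along it.
\item On a geometric fibre, at a point above $z\in Z$, the function $\tau$ is a uniformizer and $\ord(s_i/\tau)\geq w_{z,i}$ for all $i$.
\item The curve $C_{\etabar}$ is smooth and connected, and $\pi_1(C_{\etabar})\to\pi_1(U_{\kbar})$ is surjective.
\end{enumerate}
\end{lem}

\begin{proof}
Where $t=0$, the equations reduce to $H_i=0$.
Near $z\times S$, they take the form $s_i=\tau^{a_z(m_i-1)}f_i$ with $f_i$ regular.
Since $m_i\geq3$, this gives (1) and (2).

On $U$ we may set $t=1$, and then $l_i$ is an arbitrary affine linear function on $\bA^N$.
Over $\etabar$, the $i$-th equation is thus that of a generic hyperplane section for the closed immersion $U\hookrightarrow\bA^{N+1}$ given by the coordinates and $H_i$.
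Apply Bertini's theorem \cite[Théorème 6.3]{Jou} to these $n-1$ equations in turn.
For every connected finite étale cover of $U_{\kbar}$, we find that the preimage of $C_{\etabar}$ is a smooth irreducible curve.
This proves (3).
\end{proof}

\begin{defin}\label{def_adapted}
Let $\alpha$ be a centre and let $b\in S(\kbar)$.
The pair $(\alpha,b)$ is \emph{adapted to $\cL$} if the following conditions hold:
\begin{enumerate}\itemsep=0.15cm
\item the function $\sw_x(\cEnd(\cL))$ is locally constant on $E_{\kbar}$ near $Z_{\kbar}$,
\item the morphism $\overline\cC\to S$ is smooth along $\overline C_b$, and this curve is geometrically connected,
\item $\sw(C_b,\cEnd(\cL))=\sw(C_{\etabar},\cEnd(\cL))$.
\end{enumerate}
\end{defin}

By Proposition \ref{splitting}, condition (1) provides $\cL$ with a wild type at each point of $Z$.

\begin{lem}\label{adapted_exists}
There is a power $Q\leq d^{O(1)}$ of $q$, independent of $\cL$, such that $\cL$ admits an adapted pair $(\alpha,b)$ with $b\in S(\bF_Q)$.
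\end{lem}

\begin{proof}
Let $Y\subset U\times\bA^{n-1}$ be defined by $x_i=\alpha_ix_0$ for $1\leq i\leq n-1$, where $\alpha$ is now the variable point of $\bA^{n-1}$.
For fixed $\alpha$, these equations have finitely many solutions on the ample divisor $D$, so $Y_\alpha$ is a curve.
If $\alpha\notin B$, its points at infinity are the points of $E$ above $\alpha$, and its closure is smooth there.
Apply Proposition \ref{typical} to the pairs
$$
(Y,\cEnd(\cL)),\qquad(Y,\Qlbar),\qquad(U\times B,\Qlbar)
$$
and to the sets $B_i=\bF_{q^{m_i}}-\bF_q$, which have more than $d^c$ elements for $d$ large.
As the $m_i$ are prime, the point $\alpha$ obtained in this way is a centre.
By \eqref{GOS}, the sum of the $\sw_x(\cEnd(\cL))$ over the points $x$ of $E$ above $\alpha$ takes its generic value.
Corollary \ref{DL_cor} (2) gives condition (1) near these points, hence near all of $Z_{\kbar}$ by Galois conjugation.

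Let $\cC^{\mathrm{sing}}\subset\cC$ be the locus where the Jacobian criterion for the equations of $\cC$ fails, relative to $S$.
Both $\cC$ and $\cC^{\mathrm{sing}}$ are cut out in $U\times S$ by $O(1)$ polynomials of degree $O(\sqrt d)$.
The generic fibre of $\cC^{\mathrm{sing}}$ is empty by Lemma \ref{test_curves} (3).
Apply Proposition \ref{typical} to the pairs
$$
(\cC,\cEnd(\cL)),\qquad(\cC,\Qlbar),\qquad(\cC^{\mathrm{sing}},\Qlbar)
$$
with every $B_i$ equal to $\bF_Q$, where $Q$ is the smallest power of $q$ exceeding $d^c$.
We get $b\in S(\bF_Q)$ such that $\cC^{\mathrm{sing}}_b$ is empty and $h^2_c(C_b,\Qlbar)=1$.
Together with Lemma \ref{test_curves} (1), this gives condition (2).
Condition (3) follows from \eqref{GOS}.
\end{proof}

\begin{prop}\label{rigidity}
Let $\cL$ and $\cL'$ be semisimple local systems of rank $r<p$ bounded by $(\Sigma,dD)$, and let $(\alpha,b)$ be adapted to both.
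Assume that
\begin{enumerate}\itemsep=0.15cm
\item for every $z\in Z$, their wild types at $z$ have the same $w_z$-truncation,
\item their restrictions to $C_b$ are geometrically isomorphic.
\end{enumerate}
Then $\cL$ and $\cL'$ are geometrically isomorphic.
\end{prop}

\begin{proof}
Let $\cM$ range over the three sheaves $\cEnd(\cL)$, $\cHom(\cL,\cL')$ and $\cEnd(\cL')$.

Consider a point of $\overline C_{\etabar}$ above $z\in Z$, and choose $\nu$ which works for both $\cL$ and $\cL'$ in Proposition \ref{splitting}.
Adjoin $\tau^{1/\nu}$ to the completed local field at this point.
By Lemma \ref{test_curves} (2), the resulting map to $U$ is the composite of $\theta$ with an arc satisfying \eqref{tangent_arc} for $w=w_z$.
By (1), the sheaves $\overline\cL$ and $\overline{\cL'}$ therefore have isomorphic restrictions to the wild inertia group of the point.
It follows that $\sw(C_{\etabar},\cM)$ is the same for the three sheaves.

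By (2), the same is true of $\sw(C_b,\cM)$.
Since $(\alpha,b)$ is adapted to $\cL$, we deduce that
$$
\sw(C_b,\cM)=\sw(C_{\etabar},\cM)
$$
for each $\cM$.
The proper morphism $\overline\cC\to S$ is smooth over a neighbourhood of $b$, so Corollary \ref{DL_cor} (2) gives
$$
h^2_c(C_{\etabar},\cM)=h^2_c(C_b,\cM).
$$
By (2) again, the right-hand side is the same for the three sheaves.
By Lemma \ref{test_curves} (3), the left-hand side is the dimension of the coinvariants of $\pi_1(U_{\kbar})$ on $\cM$.

The restrictions of $\cL$ and $\cL'$ to the normal subgroup $\pi_1(U_{\kbar})$ are semisimple.
If $e_i$ and $e_i'$ are the multiplicities in them of the irreducible representations, we have shown that
$$
\sum_i e_i^2=\sum_i e_ie_i'=\sum_i e_i'^{\,2}.
$$
Hence $\sum_i(e_i-e_i')^2=0$.
\end{proof}

\begin{thm}\label{upper_bound}
For every profile $\Sigma$ of rank $r<p$, we have
$$
\log_qN(\Sigma,dD)\leq\kappa(\Sigma)\cdot v(d)+O(d^{n-1/2}\log d).
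$$
\end{thm}

\begin{proof}
Choose a representative $\cL$ of each class and an adapted pair for it as in Lemma \ref{adapted_exists}.
The number of possible pairs is $q^{O(\sqrt d)}$, so we may fix $(\alpha,b)$.
By Proposition \ref{rigidity}, it remains to count the restrictions to $C_b$ and the truncated wild types.

By \eqref{degree_Z}, the curve $\overline C_b\subset\bP^N$ has degree $O(d^{(n-1)/2})$, hence genus $O(d^{n-1})$.
The Artin conductor of the semisimplification of $\cL|_{C_b}$ is at most the restriction of $r(\lceil d\rceil+1)D$, which has degree $O(d^{(n+1)/2})$.
Both quantities are $O(d^{n-1/2})$ because $n\geq2$.
Each irreducible summand of $\cL$ is a twist of a pure sheaf by Lafforgue's theorem (see \cite[Corollary 4.5]{EK}).
So $\cL|_{C_b}$ is geometrically semisimple \cite[Théorème 3.4.1 (iii)]{Del80}, and it is geometrically isomorphic to its semisimplification.
By Lemma \ref{curve_count}, the number of possible restrictions, up to geometric isomorphism, is at most
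$$
Q^{O(d^{n-1/2})}=q^{O(d^{n-1/2}\log d)}.
$$

For $z\in Z$, Proposition \ref{splitting} allows us to apply Proposition \ref{type_count} with $k'=k(z)$, $L=a_zd$, $w=w_z$ and $\kappa=\kappa(\Sigma)$.
Since $|w_z|=O(\sqrt d)$ and $a_z=O(1)$, the logarithm in base $q$ of the number of truncated wild types at $z$ is at most
$$
a_z\deg z\cdot\frac{\kappa(\Sigma)d^n+O(d^{n-1/2})}{n!\,(m_1-2)\cdots(m_{n-1}-2)}+O(\log d).
$$
By \eqref{degree_Z}, the sum over $Z$ is
$$
\bigl(\kappa(\Sigma)\,v(d)+O(d^{n-1/2})\bigr)\prod_{i=1}^{n-1}\frac{m_i}{m_i-2}.
$$
The product is $1+O(d^{-1/2})$, and the theorem follows.
\end{proof}

\section{Lower bounds}

\begin{lem}\label{characters}
For $d$ large, there is a finite $p$-group $\Xi_d$ of characters of $\pi_1(U_{\kbar})$ with the following properties.
\begin{enumerate}\itemsep=0.15cm
\item Every element of $\Xi_d$ extends to a character of $\pi_1(U)$ with Swan conductors bounded by $dD$.
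\item $\log_q|\Xi_d|\geq v(d)-O(d^{n-1/2})$.
\item The Artin--Schreier character of any given $f\in\cO(U)$ lies in $\Xi_d$ for all large $d$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $e\geq1$ with $p^e\leq\sqrt d<p^{e+1}$, and let $d'$ be the largest multiple of $p^e$ not exceeding $d$.
For $m\in\{d',d'/p\}$, let $\fil_m\subset W_e(\cO(U))$ be the set of vectors $(a_0,\dots,a_{e-1})$ with
$$
a_i\in H^0(X,\cO(p^{i+1-e}mD)).
$$
It is a subgroup, by the homogeneity of the Witt polynomials.
Let $\Xi_d$ be the image of $\fil_{d'}$ in $H^1(U_{\kbar},\bZ/p^e)$.
Property (1) follows from \eqref{brylinski}, and (3) is seen on the vector $(0,\dots,0,f)$.

An element of the kernel of $\fil_{d'}\to\Xi_d$ has the form $c+(F-1)a$ with $c\in W_e(k)$ and $a\in W_e(\cO(U))$.
For the valuation attached to a component of $D$, denote the quantity \eqref{brylinski} by $\|a\|$.
This function is ultrametric and satisfies $\|Fa\|=p\|a\|$, so $\|(F-1)a\|=p\|a\|$.
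As $X$ is normal, we get $a\in\fil_{d'/p}$.
The kernel thus has at most $q^e|\fil_{d'/p}|$ elements, and
$$
\log_q|\Xi_d|\geq\dim H^0(X,\cO(d'D))-\dim H^0(X,\cO(p^{-e}d'D))-e.
$$
Since $d-d'$ and $p^{-e}d'$ are $O(\sqrt d)$, asymptotic Riemann--Roch gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
In view of Theorem \ref{upper_bound}, only the lower bound is left.
Choose $\lambda\in\Sigma$ with $\sum\lambda_i^n=\kappa(\Sigma)$.
Take $\chi_i\in\Xi_{\lambda_id}$ if $\lambda_i>0$, and $\chi_i$ trivial otherwise.
Extend the $\chi_i$ to $\pi_1(U)$. Their direct sum is bounded by $(\Sigma,dD)$, and each geometric isomorphism class arises at most $r!$ times.
We conclude by Lemma \ref{characters} (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_swan}]
Two irreducible local systems are twists of each other if and only if they are geometrically isomorphic.
The profile $\{\sum\lambda_i\leq1\}$ has $\kappa=1$ in every rank.
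So Theorem \ref{upper_bound}, applied in the ranks $1,\dots,r$, gives the upper bound.
The lower bound is Lemma \ref{characters}.
\end{proof}

\begin{lem}\label{non_trivial}
Let $K$ be the function field of a variety over $\kbar$ and let $f,g\in K$, with $df\neq0$ and $g\neq0$.
There is $m\geq1$ such that $f^mg$ is not of the form $h^p-h$ with $h\in K$.
\end{lem}

\begin{proof}
Choose a derivation $\partial$ of $K$ with $\partial f\neq0$ and a divisorial valuation with $\ord f<0$.
There is a constant $c$ such that $\ord\partial h\geq\ord h-c$ for all $h\in K$.
Let $m$ be large, in a fixed class modulo $p$ for which $mg\,\partial f+f\,\partial g\neq0$.
If $f^mg=h^p-h$, then $\ord h=\ord(f^mg)/p$ and
$$
f^{m-1}(mg\,\partial f+f\,\partial g)=-\partial h.
$$
Taking valuations gives $m\ord f\geq(m/p)\ord f-O(1)$, which fails for $m$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_log}]
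The first assertion is Theorem \ref{thm_main} for $\Sigma=[0,1]^r$. It also gives the upper bound in the second.

Let $\pi:U'\to U$ be a geometrically connected finite étale cover of degree $r$.
Let $X'$ be the normalization of $X$ in $U'$ and let $D'$ be the pullback of $D$.
Then $D'$ is ample and $(D'^{\,n})=r(D^n)$.
Lemma \ref{characters}, applied to $(X',D')$, gives a group $\Xi'_d$ with
$$
\log_q|\Xi_d'|\geq r\cdot v(d)-O(d^{n-1/2}).
$$
Since $r<p$, the cover $\pi$ is tame on every curve.
Induction along a tame extension divides slopes by the ramification index.
So for $\chi\in\Xi'_d$, extended to $\pi_1(U')$, the local system $\pi_*\chi$ has log conductors bounded by $dD$.

By Mackey's criterion, $\pi_*\chi$ is geometrically irreducible unless $\mathrm{pr}_1^*\chi=\mathrm{pr}_2^*\chi$ on a connected component $Y$ of $(U'\times_UU')_{\kbar}$ other than the diagonal.
For each $Y$, this condition defines a subgroup of $\Xi'_d$, and we claim that it is proper for $d$ large.
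As $U'$ is affine, there is $a\in\cO(U')$ such that $g:=\mathrm{pr}_1^*a-\mathrm{pr}_2^*a$ is nonzero on $Y$.
Choose $f\in\cO(U)$ with $df\neq0$.
By Lemma \ref{non_trivial}, for some $m$ the Artin--Schreier character of $f^ma$ has distinct pullbacks to $Y$.
The claim follows from Lemma \ref{characters} (3).

There are at most $r-1$ components $Y$, and a proper subgroup of $\Xi_d'$ has index at least $p$.
Hence $\pi_*\chi$ is geometrically irreducible for at least $|\Xi'_d|/p$ characters $\chi$.
Since $\chi$ occurs in $\pi^*\pi_*\chi$, each geometric isomorphism class comes from at most $r$ of them.
This gives the lower bound.
\end{proof}

\begin{thebibliography}{SFFK23}

\bibitem[And07]{And}
Y.~André, \emph{Structure des connexions méromorphes formelles de plusieurs variables et semi-continuité de l'irrégularité}, Invent. Math. \textbf{170} (2007).

\bibitem[Bry83]{Bry}
J.-L.~Brylinski, \emph{Théorie du corps de classes de Kato et revêtements abéliens de surfaces}, Ann. Inst. Fourier \textbf{33} (1983).

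\bibitem[Del80]{Del80}
P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IHÉS \textbf{52} (1980).

\bibitem[Del15]{Del15}
P.~Deligne, \emph{Comptage de faisceaux $l$-adiques}, Astérisque \textbf{369} (2015).

\bibitem[DF13]{DF}
P.~Deligne and Y.~Flicker, \emph{Counting local systems with principal unipotent local monodromy}, Ann. of Math. \textbf{178} (2013).

\bibitem[Dri81]{Dri81}
V.~Drinfeld, \emph{The number of two-dimensional irreducible representations of the fundamental group of a curve over a finite field}, Funct. Anal. Appl. \textbf{15} (1981).

\bibitem[EK12]{EK}
H.~Esnault and M.~Kerz, \emph{A finiteness theorem for Galois representations of function fields over finite fields (after Deligne)}, Acta Math. Vietnam. \textbf{37} (2012).

\bibitem[FKM13]{FKM}
É.~Fouvry, E.~Kowalski and Ph.~Michel, \emph{Counting sheaves using spherical codes}, Math. Res. Lett. \textbf{20} (2013).

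\bibitem[HS23]{HS}
D.~Hansen and P.~Scholze, \emph{Relative perversity}, Comm. Amer. Math. Soc. \textbf{3} (2023).

\bibitem[Har74]{Har}
G.~Harder, \emph{Chevalley groups over function fields and automorphic forms}, Ann. of Math. \textbf{100} (1974).

\bibitem[HT25a]{HTa}
H.~Hu and J.-B.~Teyssier, \emph{Estimates for Betti numbers and relative Hermite--Minkowski theorem for perverse sheaves}, arXiv:2502.11060.

\bibitem[HT25b]{HTb}
H.~Hu and J.-B.~Teyssier, \emph{Characteristic cycle and wild Lefschetz theorems}, arXiv:2502.11064.

\bibitem[JPSS81]{JPSS}
H.~Jacquet, I.~Piatetski-Shapiro and J.~Shalika, \emph{Conducteur des représentations du groupe linéaire}, Math. Ann. \textbf{256} (1981).

\bibitem[Jou83]{Jou}
J.-P.~Jouanolou, \emph{Théorèmes de Bertini et applications}, Progr. Math. \textbf{42}, Birkhäuser, 1983.

\bibitem[Kato89]{Kato}
K.~Kato, \emph{Swan conductors for characters of degree one in the imperfect residue field case}, Contemp. Math. \textbf{83} (1989).

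\bibitem[Katz88]{Katz88}
N.~Katz, \emph{Gauss sums, Kloosterman sums, and monodromy groups}, Ann. of Math. Stud. \textbf{116}, Princeton University Press, 1988.

\bibitem[Katz01]{Katz01}
N.~Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. \textbf{7} (2001).

\bibitem[Ked05]{Ked}
K.~Kedlaya, \emph{More étale covers of affine spaces in positive characteristic}, J. Algebraic Geom. \textbf{14} (2005).

\bibitem[Laf02]{Laf}
L.~Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. \textbf{147} (2002).

\bibitem[Lau81]{Lau}
G.~Laumon, \emph{Semi-continuité du conducteur de Swan (d'après P. Deligne)}, Astérisque \textbf{82--83} (1981).

\bibitem[SFFK23]{SFFK}
W.~Sawin, A.~Forey, J.~Fresán and E.~Kowalski, \emph{Quantitative sheaf theory}, J. Amer. Math. Soc. \textbf{36} (2023).

\bibitem[Yu23]{Yu}
H.~Yu, \emph{Comptage des systèmes locaux $\ell$-adiques sur une courbe}, Ann. of Math. \textbf{197} (2023).

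\end{thebibliography}
\end{document}
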